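\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}{Question}

\newcommand{\bdd}{\partial}
\def\zed{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\M{{\mathcal M}}

\begin{document}

\title{Milnor fibers and multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By a theorem of McLean, the multiplicity of an isolated hypersurface singularity is determined by its link, viewed as a contact submanifold of the sphere. The Milnor fiber is the page of the associated open book, and one can ask whether the page alone determines the multiplicity.

We show that it does not. Any finitely many integers greater than two are the multiplicities of isolated singularities in $\C^3$ whose Milnor fibers are all diffeomorphic, and indeed Weinstein deformation equivalent.

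One step of the proof resembles a device of Gompf and Scharlemann, in which an extra $2$-handle is carried around a torus and back, changing the other handles as it goes. Here the extra handles are borrowed from the Milnor fiber itself.
\end{abstract}

\maketitle

\section{Introduction: Review of the multiplicity question}

Let $f:(\C^3,0)\to(\C,0)$ be a holomorphic germ with an isolated critical point. Its {\em multiplicity} is the lowest degree that occurs in its Taylor series. The surface $f=0$ meets a small sphere $S^5$ in a contact $3$-manifold, the {\em link}. The link is the binding of an open book on $S^5$, whose page $M_f$ is the {\em Milnor fiber}: the part of a nearby level set $f=\epsilon$ that lies inside the sphere \cite{Mi}. The Milnor fiber is a Stein domain, hence a Weinstein domain, and is well defined up to deformation. (See \cite{Ke} for the symplectic background.)

Zariski asked whether the multiplicity is determined by the embedded topological type \cite{Za}. With contact structures included, the answer is known, in every dimension:

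\begin{thm}[McLean \cite{Mc}]\label{thm:mclean}
Isolated hypersurface singularities whose links are contactomorphic as embedded submanifolds have the same multiplicity and the same log canonical threshold.
\end{thm}

The proof uses the Milnor fiber together with its symplectic monodromy, as does the proof that $\mu$-constant families are equimultiple \cite{FP}. At the other extreme, the abstract link is not enough. The links of $x^2+y^7+z^{14}$ and $x^3+y^4+z^{12}$ are the same circle bundle over a surface of genus three, and so they are contactomorphic \cite{CNP}. But these two singularities have Milnor numbers $78$ and $66$, so their Milnor fibers tell them apart at once. This leaves the intermediate case, in which we keep the page and forget the monodromy:

\begin{quest}\label{quest}
Does the Milnor fiber of an isolated singularity in $\C^3$, as a smooth manifold or as a Weinstein domain, determine the multiplicity?
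\end{quest}

There is some evidence in favor. When the link is a rational homology sphere, it alone determines the multiplicity of a suspension $g(x,y)+z^n$ \cite{MN}, and of a Newton nondegenerate singularity \cite{BN}. Artal's singularities with the same link and characteristic polynomial but different embedded types \cite{Ar} have equal multiplicities. We know of no earlier answer to either form of the question. We show that both answers are negative.

\begin{thm}\label{thm:main}
For any integers $3\leq a_1<\dots<a_r$, there are polynomials $f_1,\dots,f_r$ with isolated singularities at $0\in\C^3$, of multiplicities $a_1,\dots,a_r$, whose Milnor fibers are all Weinstein deformation equivalent. In particular, the Milnor fibers are diffeomorphic and have exact symplectomorphic completions.
\end{thm}

The examples need not be elaborate. The following two are suspensions, and are Newton nondegenerate.

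\begin{thm}\label{thm:example}
For all sufficiently large $m$, the singularities
$$x^4+x^2z^{18m}+y^9+z^{90m} \qquad\text{and}\qquad x^3+y^{13}+y^5z^{24m}+z^{84m},$$
of multiplicities $4$ and $3$, have Weinstein deformation equivalent Milnor fibers.
\end{thm}

The method has a parallel in work on Property R. Gompf and Scharlemann \cite[Section 5]{GS} exhibit links that appear not to be related by handle slides, but that become so when a canceling pair of handles is added. The new $2$-handle lies on a torus, with framing $\pm1$ relative to it. It travels once around the torus and comes back unchanged, having twisted every handle in its path. We apply a similar move to the handles of a Lefschetz fibration on $M_f$. Extra handles of this kind turn out to convert one fibration into another whenever some elementary invariants agree. After the substitution $z\mapsto z^m$, the Milnor fiber contains enough copies of the extra handles that none need be added.

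The algebra used to organize the slides follows Auroux's stable classification of Lefschetz fibrations \cite{Au}, the factorization semigroups of Kulikov and Kharlamov \cite{KK}, and the Conway--Parker theorem \cite[Appendix]{FV}. Twists absorbed by vanishing cycles have been used to identify closed complex surfaces by Catanese and Wajnryb \cite{CW}, and recently for Horikawa surfaces \cite{AK}, \cite{AAK}. We also depend on theorems of Portilla Cuadrado and Salter \cite{PS} and of Randal-Williams \cite{RW} about framed mapping class groups, which are stated in the next section.

\section{Milnor fibers as words in vanishing cycles}\label{sect:words}

Let $\Sigma$ be a compact oriented surface with connected boundary. A {\em framing} of $\Sigma$ is a homotopy class of nowhere zero vector fields. It gives each oriented simple closed curve a winding number, and the curve is {\em admissible} if this number is zero. A separating curve has odd winding number, so admissible curves are nonseparating. The winding number plus one, reduced mod $2$, defines a quadratic form on $H_1(\Sigma;\zed/2)$, whose Arf invariant is called the Arf invariant of the framing.

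Two framings differ by a class in $H^1(\Sigma)=H^1(\Sigma,\bdd\Sigma)$, so it does not matter whether homotopies are required to fix the boundary. Let $\Gamma$ be the stabilizer of the framing in the mapping class group of $\Sigma$ rel boundary. The Dehn twist $T_c$ about an admissible curve $c$ lies in $\Gamma$.

A {\em word} is a finite sequence $w=c_1\cdots c_N$ of isotopy classes of admissible curves. Its {\em length} is $|w|=N$ and its {\em product} is $\pi(w)=T_{c_1}\cdots T_{c_N}$. Attach $2$-handles to $\Sigma\times D^2$ along these curves, placed in successive pages, with framing $-1$ relative to the pages. The result is a Weinstein domain $X(w)$ with a Lefschetz fibration over the disk. Up to deformation, $X(w)$ is unchanged by applying a diffeomorphism of $\Sigma$ to $w$, and by the {\em Hurwitz move}
$$c\,d\ \longleftrightarrow\ T_c(d)\,c$$
on adjacent letters. (See \cite[Section 6]{GP}.) We regard words that differ by Hurwitz moves as equal.

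Words arise from plane curves as follows. Let $B\subset\C^2$ be a closed ball and $D\subset\C$ a closed disk. A holomorphic function $f$ defined near $B\times D$ gives curves $C_z=\{f(\cdot,\cdot,z)=0\}\cap B$. Call $f$ a {\em family} if each $C_z$ is smooth along $\bdd B$ and transverse to it, and $C_z$ is smooth when $z\in\bdd D$. In all of our families, a smooth $C_z$ is a connected surface $\Sigma$ with connected boundary.

The smooth curves are framed by the vector field $(f_y,-f_x)$. This framing is preserved by parallel transport, and the vanishing cycle of a node is admissible for it. After adding a small generic polynomial to $f$, the function $z$ is a Lefschetz fibration on the zero set, and its vanishing cycles form a word $w(f)$. We will compute with three rules:

\begin{enumerate}
\item The word is unchanged when $f$ is deformed through families, the fibers being identified by parallel transport. Indeed, the nongeneric perturbations lie in a proper analytic subset, which paths can avoid. For the same reason the word does not depend on the perturbation.
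\item The word is the product of the local words at the singular points of the curves $C_z$, transported to one fiber along a distinguished system of arcs.
\item If $D$ is centered at $0$, the word of $f(x,y,z^m)$ is $w(f)^m$. To see this, perturb $f$ so that $C_0$ is smooth, and lift a system of arcs from $0$ to the $m$ sectors of the branched cover.
\end{enumerate}

Suppose now that $f$ has an isolated singularity at the origin, and that $f(x,y,0)$ has an isolated irreducible singularity. Taking $B$ small and $D$ much smaller, we get a family and hence a word $w(f)$. The next fact is standard.

\begin{prop}\label{prop:fiber}
The Milnor fiber $M_f$ is Weinstein deformation equivalent to $X(w(f))$.
\end{prop}

\begin{proof}
Put $r_0=|x|^2+|y|^2$ and $r_1=|z|^2$. Along a real analytic arc leaving the origin, each $r_i$ is either identically zero or initially strictly increasing. So by the curve selection lemma \cite[Section 3]{Mi}, near the origin $f^{-1}(0)-\{0\}$ carries a vector field along which each $r_i$ strictly increases wherever it is nonzero. Thus $f^{-1}(0)$ is transverse to the boundary of every small neighborhood $\{\chi(r_0,r_1)\leq1\}$ of the origin with $\chi$ convex and strictly increasing in both variables.

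These strictly pseudoconvex domains include the round balls and the roundings of $B\times D$, and we can interpolate linearly between the functions $\chi$. For small $\epsilon$ we get a Stein deformation from $M_f$ to the rounding of $f^{-1}(\epsilon)\cap(B\times D)$. A further small perturbation of $f-\epsilon$ makes this the total space of a Stein Lefschetz fibration with word $w(f)$. That total space deforms to $X(w(f))$ by \cite[Section 6]{GP}.
\end{proof}

For coprime $p,q\geq2$, let $\Sigma_{p,q}$ be the Milnor fiber of $x^p+y^q$, which is the fiber surface of the $(p,q)$ torus knot. The word $H_{p,q}=w(x^p+y^q+z)$ is a distinguished basis of vanishing cycles. Its product is the monodromy of the knot, so
\begin{equation}\label{eq:torus}
|H_{p,q}|=(p-1)(q-1),\qquad \pi(H_{p,q})^{pq}=T_{\bdd\Sigma_{p,q}}.
\end{equation}

The quadratic form of the framing and the mod $2$ Seifert form both take the value $1$ on each curve of this basis, so they agree. The Arf invariant of $\Sigma_{p,q}$ is therefore that of the torus knot,
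\begin{equation}\label{eq:arf}
(p^2-1)(q^2-1)/24 \pmod 2.
\end{equation}
The same argument applies when $\Sigma_{p,q}$ appears as a local Milnor fiber inside a larger curve, with the framing it inherits.

Say that a germ has {\em type} $(p,q,k)$ if it equals $x^p+y^q+z^k$ plus terms of higher weight, for the weights $(1/p,1/q,1/k)$. Weighted rescaling deforms such a germ to $x^p+y^q+z^k$ through families. By rules (1) and (3), its word is $H_{p,q}^k$.

Here are the results on framings that we need.

\begin{thm}\label{thm:known}
Let $\Sigma$ be a framed surface of genus $g$ with connected boundary.
\begin{enumerate}
\item[(a)] If $g\geq2$, then $\Sigma$ is determined up to orientation and framing preserving diffeomorphism by $g$ and the Arf invariant \cite{RW}, \cite{Ka}.
\item[(b)] If $\Sigma=\Sigma_{a,b}$ with $3\leq a<b$ and $g\geq5$, then the twists about the letters of $H_{a,b}$ generate $\Gamma$, and $\Gamma$ acts transitively on the admissible curves \cite[Theorems A and B]{PS}.
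\item[(c)] If $g\geq10$, then $H_2(\Gamma;\zed)=0$ \cite{RW}.
\end{enumerate}
\end{thm}

For the transitivity in (b), it is shown in \cite{PS} that every admissible curve is a vanishing cycle, and the vanishing cycles form a single orbit of the monodromy group. For (c), it is shown in \cite{RW} that in degrees $k$ with $6k\leq 2g-8$, the homology of $\Gamma$ is that of a component of $\Omega^\infty\Sigma^{-2}\mathbb S$, where $\mathbb S$ is the sphere spectrum. That space has $\pi_1=\pi_3^s=\zed/24$ and $\pi_2=\pi_4^s=0$. A cyclic group has trivial second homology, so $H_2$ vanishes by Hopf's exact sequence.

\section{How spare handles can help simplify}\label{sect:spare}

In this section $\Sigma=\Sigma_{a,b}$, with $3\leq a<b$ and genus at least $10$. Let $\M$ be the monoid of words, modulo Hurwitz moves. The group $\Gamma$ acts on $\M$ by automorphisms, letter by letter.

Consider an extra handle along a curve $c$, added to those of a word $v$. It lies on the torus $c\times S^1\subset\Sigma\times S^1$, with framing $-1$ relative to that torus. This is the fishtail configuration of \cite[Section 5]{GS} and \cite[Lemma 2.2]{Go}. Carry the extra handle around the torus, sliding over it each strand of $v$ that it meets. It arrives unchanged, and each letter of $v$ has acquired a twist: $cv=T_c(v)\,c$. For a whole word $u$ of extra handles, this becomes
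\begin{equation}\label{eq:carry}
u\,v=\pi(u)(v)\,u.
\end{equation}
Since $\pi(u)$ permutes $\M$, it follows that $u\M=\M u$. We may therefore say that $u$ {\em divides} a word without specifying a side. In particular, both $u$ and $v$ divide $uv$.

We first see what can be done with an unlimited supply of extra handles.

\begin{lemma}\label{lemma:stable}
If $\pi(v)=\pi(w)$ and $|v|=|w|$, then $vu=wu$ for some $u\in\M$.
\end{lemma}

\begin{proof}
Write $v\approx w$ if $vu=wu$ for some $u$. The same equation then holds with $u$ replaced by any word that it divides. It follows that $\approx$ is transitive, since $u$ and $u'$ both divide $uu'$. It also follows that $\approx$ is preserved by right multiplication by a word $t$, since $u$ divides $tu$. Clearly $\approx$ is preserved by left multiplication and by $\Gamma$.

By definition, $vt\approx wt$ implies $v\approx w$. If $tv\approx tw$, then (\ref{eq:carry}) and right cancellation give $\pi(t)(v)\approx\pi(t)(w)$, and again $v\approx w$. So the quotient monoid $\M/\!\approx$ is cancellative. Any two of its elements have a common multiple, so by Ore's theorem it embeds in its group of fractions $G$. We must show that an element of $G$ is determined by its product and its length.

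These define homomorphisms $\pi:G\to\Gamma$ and $G\to\zed$, and $\pi$ is onto by Theorem \ref{thm:known}(b). The admissible curves generate $G$. By (\ref{eq:carry}),
$$h\,c\,h^{-1}=\pi(h)(c)$$
for every admissible curve $c$ and every $h\in G$. Hence the kernel $K$ of $\pi$ is central. Also, since $\Gamma$ is transitive on admissible curves, all the generators are conjugate, so length is an isomorphism $H_1(G)\to\zed$. The central extension gives an exact sequence
$$H_2(\Gamma)\to K\to H_1(G).$$
The first group vanishes by Theorem \ref{thm:known}(c). Thus length is injective on $K$, as required.
\end{proof}

In \cite{GS} the extra handle comes with a canceling $1$-handle, so that the manifold is unchanged. Here the word $u$ does change the manifold. Instead of adding it, we will find it among the handles already present. Call a word {\em full} if the twists about its letters generate $\Gamma$.

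\begin{lemma}\label{lemma:divide}
If $w$ is full, then every word divides some power of $w$.
\end{lemma}

\begin{proof}
Let $S\subset\M$ be the set of words that divide some power of $w$. It contains the letters of $w$, and any divisor of an element of $S$ lies in $S$. It is also closed under multiplication: if $w^i=uu'$ and $w^j=vv'$, then $w^{i+j}=u(u'v)v'$, and $u'v\in v\M$.

Suppose the curves $c$ and $d$ lie in $S$. Then so do
$$cd=T_c(d)\,c\qquad\text{and}\qquad dc=c\,T_c^{-1}(d),$$
and hence so do the curves $T_c^{\pm1}(d)$. Letting $c$ run through the letters of $w$, we see that the set of curves in $S$ is invariant under $\Gamma$. By transitivity, $S$ contains every admissible curve, so $S=\M$.
\end{proof}

\begin{prop}\label{prop:powers}
Suppose $v$ and $w$ are full words with the same product and the same length. Then $v^m=w^m$ for all sufficiently large $m$.
\end{prop}

\begin{proof}
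Lemma \ref{lemma:stable} gives a word $u$ with $vu=wu$. Put $u'=\pi(v)(u)=\pi(w)(u)$. Then $u'v=u'w$, by (\ref{eq:carry}). By Lemma \ref{lemma:divide}, there is an $N$ for which $v^N\in u\M$ and $w^N\in\M u'$. Therefore
$$v\,v^N=w\,v^N\qquad\text{and}\qquad w^N\,v=w^N\,w.$$
Let $m\geq2N$. The first equation, applied repeatedly, changes $v^m$ to $w^{m-N}v^N$. There are now at least $N$ copies of $w$, so the second equation changes the remaining copies of $v$ to $w$, one at a time.
\end{proof}

\section{Singularities whose words have the same product and length}\label{sect:examples}

It remains to find singularities of different multiplicities to which Proposition \ref{prop:powers} applies. By (\ref{eq:torus}), the word of $x^a+y^b+z^{ab}$ has product $T_{\bdd\Sigma}$, whatever the exponents. But for a fixed genus, its length decreases as the multiplicity $a$ increases. We make up the difference with smaller singularities placed inside the curve, in a weighted version of Yomdin's construction \cite{Yo}. The useful pair is $x^2+y^9$ and $x^3+y^5$. Both have genus $4$ and, by (\ref{eq:arf}), Arf invariant zero. Yet
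\begin{equation}\label{eq:pair}
|H_{2,9}^{18}|=144\qquad\text{and}\qquad|H_{3,5}^{15}|=120,
\end{equation}
although each of these two words has the boundary twist as its product.

Fix coprime integers $3\leq a<b$, and let $\Lambda$ be the affine space of polynomials
$$x^a+y^b+\sum_{i/a+j/b<1}c_{ij}x^iy^j.$$
Near infinity, the corresponding affine curves form a trivial family of annuli over $\Lambda$. We may thus work with the entire curves, in place of their intersections with a large ball. The smooth curves correspond to a connected open subset of $\Lambda$, and each is a copy of the framed surface $\Sigma_{a,b}$. For $P\in\Lambda$ and $z\in\C$, put
$$P^{[z]}(x,y)=z^{ab}P(x/z^b,\,y/z^a).$$
This is polynomial in $z$ and lies in $\Lambda$, and $P^{[0]}=x^a+y^b$. For $z\neq0$, the curve $P^{[z]}=0$ is a rescaled copy of the curve $P=0$.

\begin{lemma}\label{lemma:nest}
Let $F(x,y,z)$ be a polynomial for which $F_z=F(\cdot,\cdot,z)$ lies in $\Lambda$ for every $z$. Suppose the curve $F_0=0$ has finitely many singular points, and that at the $j$th of them, after translating coordinates, $F$ has type $(p_j,q_j,n_jp_jq_j)$. Then $f=(F_z)^{[z]}$ has an isolated singularity at the origin, and
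$$w(f)=H_{a,b}^{ab}\cdot\prod_j H_{p_j,q_j}^{n_jp_jq_j}.$$
Here the $j$th factor lies on a subsurface $\Sigma_j\cong\Sigma_{p_j,q_j}$ of $\Sigma=\Sigma_{a,b}$, and the subsurfaces $\Sigma_j$ are disjoint. In particular,
$$\pi(w(f))=T_{\bdd\Sigma}\prod_jT_{\bdd\Sigma_j}^{n_j},$$
and $w(f)$ is full if $\Sigma$ has genus at least $5$.
\end{lemma}

\begin{proof}
Choose $\rho$ so that the curve $F_z=0$ is smooth for $0<|z|\leq2\rho$. This is possible near the singular points because of their type, and elsewhere because smoothness is an open condition. Then $f(\cdot,\cdot,z)=0$ is smooth for small $z\neq0$, and $f(x,y,0)=x^a+y^b$. So the singularity is isolated.

Take $D$ to be the disk of radius $\rho$, shrinking $\rho$ if necessary. Deform $f$ to
$$f_\eta=(F_{z-\eta})^{[z]},\qquad 0<\eta<\rho/2.$$
This is a deformation through families. The only singular curves of $f_\eta$ lie over $z=0$ and $z=\eta$.

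On a small disk about $\eta$, rescaling identifies $f_\eta$ with the family $F$ near $z=0$. So this point contributes the words $H_{p_j,q_j}^{n_jp_jq_j}$, on the disjoint Milnor fibers of the singular points of $F_0$.

On a small disk about $0$, deform $f_\eta$ through $(F_{sz-\eta})^{[z]}$, with $s$ going from $1$ to $0$, to the family $P^{[z]}$, where $P=F_{-\eta}$ defines a smooth curve. Then move $P$ to $x^a+y^b+1$ through smooth curves in $\Lambda$. Throughout, only the curve over $z=0$ is singular. The final family is $x^a+y^b+z^{ab}$, so this point contributes $H_{a,b}^{ab}$.

The remaining assertions follow from (\ref{eq:torus}) and Theorem \ref{thm:known}(b).
\end{proof}

To compare two such words, we must put them on the same framed surface.

\begin{lemma}\label{lemma:match}
Let $\Sigma$ and $\Sigma'$ be framed surfaces of genus $g\geq4s+2$, containing disjoint genus $4$ subsurfaces $\Sigma_1,\dots,\Sigma_s$ and $\Sigma'_1,\dots,\Sigma'_s$, respectively. Suppose that all of these surfaces have connected boundary and Arf invariant zero. Then some orientation and framing preserving diffeomorphism $\Sigma\to\Sigma'$ carries each $\Sigma_j$ to $\Sigma'_j$.
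\end{lemma}

\begin{proof}
Choose a subsurface $\Sigma_0\subset\Sigma$ of genus $g-4s$, with connected boundary and disjoint from the others. Then $H_1(\Sigma)$ is the orthogonal sum of the $H_1(\Sigma_j)$, $0\leq j\leq s$, so $\Sigma_0$ also has Arf invariant zero. Choose $\Sigma'_0$ similarly. Theorem \ref{thm:known}(a) gives framing preserving diffeomorphisms $\Sigma_j\to\Sigma'_j$, and these extend over the planar complements. The two framings now differ by a class in $H^1(\Sigma)$ that vanishes on each $H_1(\Sigma_j)$, so they agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Apply Lemma \ref{lemma:nest} to
$$F=x^4+x^2+y^9+z^{54}\qquad\text{and}\qquad F=x^3+y^{13}+y^5+z^{45},$$
with $(a,b)=(4,9)$ and $(3,13)$, respectively. In each case the curve $F_0=0$ is singular only at the origin. The types there are $(2,9,3\cdot18)$ and $(3,5,3\cdot15)$. The resulting polynomials $f$ are those of the theorem with $m=1$.

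Both $\Sigma_{4,9}$ and $\Sigma_{3,13}$ have genus $12$. The formula (\ref{eq:arf}) gives $50$ and $56$, so both have Arf invariant zero. By Lemma \ref{lemma:match}, we may regard the two words as lying on one framed surface $\Sigma$, with the same subsurface $\Sigma_1$. Both are full, and both have product $T_{\bdd\Sigma}T_{\bdd\Sigma_1}^3$. Their lengths are
$$36\cdot24+3\cdot144=1296\qquad\text{and}\qquad39\cdot24+3\cdot120=1296.$$
By Proposition \ref{prop:powers}, their $m$th powers are equal for all large $m$. These powers are the words of the singularities $f(x,y,z^m)$, by rule (3). Proposition \ref{prop:fiber} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $r\geq2$. Choose a large integer $g$ with $2g$ divisible by $24\prod_i a_i(a_i-1)$, and put
$$b_i=1+\frac{2g}{a_i-1},\qquad \ell_i=2g\,a_ib_i.$$
Then $b_i\equiv1\pmod{24a_i}$. So $a_i$ and $b_i$ are coprime, and $48$ divides $b_i^2-1$. Thus each $\Sigma_{a_i,b_i}$ has genus $g$ and Arf invariant zero. The number $\ell_i$ is the length of $H_{a_i,b_i}^{a_ib_i}$. Since
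$$a_ib_i=2g+a_i+\frac{2g}{a_i-1},$$
we have $\ell_1>\dots>\ell_r$ when $g$ is large. Therefore
$$n_j=(\ell_1-\ell_j)/24,\qquad 2\leq j\leq r,$$
are positive integers.

Let $E(y)=\prod_{j=2}^r(y-j)^{10}$, of degree $d=10(r-1)$. For $2\leq j\leq r$, let $e_j(y)$ be the polynomial of degree less than $d$ that is congruent to $1$ modulo $(y-j)^{10}$ and to $0$ modulo $(y-l)^{10}$ for the other $l$ between $2$ and $r$. We take $g$ large enough that $b_i>a_id$ for all $i$, and that $g\geq\max(10,4r)$.

Now fix $i$, and write $a=a_i$ and $b=b_i$. Let $(p_j,q_j)=(2,9)$ if $j=i$, and let $(p_j,q_j)=(3,5)$ otherwise. For a constant $c$, define
$$F=x^a+E(y)(y^{b-d}+c)+\sum_{j=2}^re_j(y)\bigl(x^{p_j}+(y-j)^{q_j}+z^{n_jp_jq_j}\bigr),$$
with the term $x^{p_j}$ omitted if $p_j=a$. The inequality $b>ad$ ensures that each $F_z$ lies in $\Lambda$.

We check the other hypothesis of Lemma \ref{lemma:nest}. Off the lines $y=j$, the curve $F_0=0$ is the level set at $-c$ of a holomorphic function independent of $c$. So it is smooth there for generic $c$, and we fix such a $c$. On the line $y=j$, the polynomial $F_0$ restricts to $x^a+x^{p_j}$ or to $x^a$. Its nonzero roots are simple, so the only singular point on this line is $(0,j)$. At that point $F$ has type $(p_j,q_j,n_jp_jq_j)$, because $q_j<10$.

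The lemma gives an isolated singularity $h_i$ with $h_i(x,y,0)=x^{a_i}+y^{b_i}$. By Lemma \ref{lemma:match}, we can put all the words $w(h_i)$ on one framed surface, with the same subsurfaces $\Sigma_2,\dots,\Sigma_r$. They are full, and each has product $T_{\bdd\Sigma}\prod_jT_{\bdd\Sigma_j}^{n_j}$. Setting $n_1=0$, we find from (\ref{eq:pair}) that
$$|w(h_i)|=\ell_i+24n_i+120\sum_{j=2}^rn_j=\ell_1+120\sum_{j=2}^rn_j,$$
which is independent of $i$.

By Proposition \ref{prop:powers}, the words $w(h_i)^m$ are all equal when $m$ is large. Choose such an $m>a_r$, and let $f_i(x,y,z)=h_i(x,y,z^m)$. The singularity of $f_i$ is isolated, since the curves over small $z\neq0$ are smooth. It has multiplicity $a_i$, since $f_i\equiv x^{a_i}+y^{b_i}$ modulo $z^m$. Its word is $w(h_i)^m$, so the theorem follows from Proposition \ref{prop:fiber}.
\end{proof}

\bigskip

{\em Remark:} The Milnor fiber does not determine the log canonical threshold either. For the two singularities of Theorem \ref{thm:example}, the Newton polyhedra give thresholds
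$$\frac{13m+1}{36m}\qquad\text{and}\qquad\frac{16m+1}{39m}$$
(see \cite{Ho}). So both conclusions of Theorem \ref{thm:mclean} fail when only the page is retained.

On the other hand, these two singularities do not answer Zariski's question. By Varchenko's formula \cite{Va} and the Thom--Sebastiani theorem, the monodromy eigenvalues of the first are all $180m$th roots of unity, while the second has an eigenvalue whose order is divisible by $13m$. Their embedded types therefore differ. Nor is there a conflict with \cite{MN} or \cite{BN}. Our words have products that act trivially on $H_1(\Sigma)$, so the links have first Betti number $2g$.

\bigskip

The argument has two limitations. It gives no explicit bound on $m$, because the word $u$ of Lemma \ref{lemma:stable} comes from the vanishing of a homology group. It also says nothing about double points. For $x^2+y^b$ the vanishing cycles generate only a hyperelliptic subgroup of $\Gamma$, so the spare handles that the argument calls for may not be there to borrow. We do not know whether a double point can share its Milnor fiber with a singularity of higher multiplicity.

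\end{document}
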